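\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Car}{\mathcal C}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title{The Ceresa cycles of supersingular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ceresa cycle of a very general complex curve of genus at least $3$ is not algebraically trivial. We show that in every odd characteristic $p$ there is a superspecial curve of genus $3$ with the same property. We also show that every superspecial curve of genus greater than $(p-1)/2$ has this property, and that this bound is sharp. The obstruction is Raynaud's pairing on locally exact differentials, which detects the Ceresa cycle in the Chow group modulo $p$.
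\end{abstract}

\section{Introduction}

A smooth projective complex curve $C$ of genus $g$ maps to its Jacobian $J$ once a base point is chosen. The Ceresa cycle of $C$ is
$$\kappa(C)=[C]-(-1)_*[C]\in \CH_1(J).$$
It is homologically trivial, so it has a class in the Griffiths group $\Griff_1(J)$ of homologically trivial one-cycles modulo algebraic equivalence. This class does not depend on the base point. It is zero if $C$ is hyperelliptic, and it is non-zero if $C$ is very general and $g\geq 3$, \cite{Ce}. Harris expressed the Abel--Jacobi image of $\kappa(C)$ by iterated integrals of pairs of one-forms and deduced that the class is non-zero for the Fermat quartic, \cite{Ha1}, \cite{Ha2}. Other methods use a place of ordinary reduction, \cite{BE}, \cite{To}, or a place of bad reduction, \cite{SS}. There are also non-hyperelliptic curves for which the class is torsion, \cite{LS}.

\medskip

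From now on the base field $k$ is algebraically closed of characteristic $p>2$. Ceresa's theorem remains true for the generic curve, \cite{Fa}, and over finite fields such cycles have been studied through the $l$-adic Abel--Jacobi map for $l\neq p$, \cite{BST}. A curve is called supersingular if its Jacobian is isogenous to a product of supersingular elliptic curves, and superspecial if its Jacobian is isomorphic to such a product. The question treated in this paper is whether the Ceresa cycle of a supersingular curve over $\Fbar$ must be algebraically trivial.

Gordon and Joshi proved that the Griffiths group of codimension two cycles on a supersingular abelian variety over $\Fbar$ is a $p$-primary torsion group, \cite{GJ}, Theorem 5.1. So in genus $3$ no $l$-adic invariant can detect the Ceresa class. They left the $p$-primary part open, and it is asserted in \cite{Gre} that this part vanishes too. We know of no supersingular curve over $\Fbar$ whose Ceresa cycle has been shown in the literature to be algebraically non-trivial.

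\medskip

Let $\Car$ be the Cartier operator and $B_C$ be the sheaf of locally exact differentials on $C$. Raynaud introduced the pairing
$$B_C\times B_C\to \Omega^1_C,\qquad \langle df,dh\rangle=\Car(f\,dh),$$
\cite{Ra}, 4.1. We say $C$ is \emph{isotropic} if this pairing vanishes identically on $H^0(C,B_C)$. The pairing takes the place of Harris's iterated integrals.

\medskip\noindent
THEOREM \ref{main}. If $C$ is not isotropic, then $\kappa(C)$ is not divisible by $p$ in $\CH_1(J)$. In particular $\kappa(C)$ is not algebraically trivial.

\medskip

With this criterion we answer the question in every odd characteristic, in the smallest possible genus.

\medskip\noindent
THEOREM \ref{genus3}. For every odd prime $p$ there is a superspecial curve of genus $3$ over $\Fbar$ which is not isotropic. Its Ceresa cycle is not algebraically trivial.

\medskip

This contradicts the assertion of \cite{Gre}. (See Remark \ref{greg}.) When the genus is large compared with $p$, no choice of curve is needed. Let $a(C)=\dim H^0(C,B_C)$ be the $a$-number of $C$.

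\medskip\noindent
THEOREM \ref{anum}. If $C$ has genus $g$ and $\kappa(C)$ is divisible by $p$ in $\CH_1(J)$, then
$$5a(C)\leq 4g+\frac{p-1}{2}.$$

\noindent
COROLLARY \ref{ssp}. The Ceresa cycle of a superspecial curve of genus $g>(p-1)/2$ is not algebraically trivial. This bound is sharp for every odd $p$.

\medskip

Ekedahl proved that a superspecial hyperelliptic curve has genus at most $(p-1)/2$, \cite{Ek}. The corollary extends his bound to all curves with algebraically trivial Ceresa cycle. For Artin--Schreier covers of the affine line we obtain a complete answer.

\medskip\noindent
THEOREM \ref{AS}. Let $C$ be the curve $y^p-y=f(x)$, where $f$ is a polynomial of degree $d$ prime to $p$. If $d\geq 3$, then $C$ is not isotropic. Hence $\kappa(C)$ is algebraically trivial if and only if $d\leq 2$.

\medskip

These curves include supersingular curves of arbitrarily large genus. The criterion also applies to all smooth Fermat curves of degree greater than $p$ (Proposition \ref{fermat}) and to some curve of each genus $g\geq 3$ (Proposition \ref{allg}). By specialization it gives non-divisibility over $\CC$ (Corollary \ref{char0}). For example, the Ceresa class of the complex curve $y^3=x^4+1$ is a non-zero torsion element of the Griffiths group (Example \ref{picard}). The criterion says nothing when $a(C)\leq 1$, and we do not treat characteristic $2$.

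\section{Locally exact differentials}

This section collects the standard facts that we need. We put $m=(p-1)/2$. A curve is smooth, projective and connected. Cohomology means Zariski cohomology of sheaves of abelian groups.

\medskip

For a smooth variety $X$ over $k$, let $B_X\subset\Omega^1_X$ be the image sheaf of $d:\OO_X\to\Omega^1_X$. The kernel of $d$ is the sheaf of $p$-th powers. The Cartier operator $\Car$ is an additive map from the sheaf of closed $i$-forms to $\Omega^i_X$. It satisfies $\Car(h^p\omega)=h\,\Car(\omega)$, it commutes with pull-back by morphisms of smooth varieties, and its kernel is the sheaf of locally exact $i$-forms, \cite{Ka}, Theorem 7.2. It also acts on closed rational forms. In local coordinates on a curve and on a surface it is given by
\begin{align}
\Car\Big(\sum c_i\,x^i\,\frac{dx}{x}\Big)&=\sum c_{pi}^{1/p}\,x^i\,\frac{dx}{x},\label{c1}\\
\Car\Big(\sum c_{i,j}\,x^iy^j\,\frac{dx}{x}\wedge\frac{dy}{y}\Big)&=\sum c_{pi,pj}^{1/p}\,x^iy^j\,\frac{dx}{x}\wedge\frac{dy}{y}.\label{c2}
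\end{align}
If $D$ is a curve on a smooth projective surface $S$, then \eqref{c2} shows that $\Car$ preserves $\Omega^2_S(D)$ and commutes with the residue map $\Omega^2_S(D)\to\Omega^1_D$.

\medskip

For $X$ smooth and projective of dimension $n$, let $\Tr_X:H^n(X,\Omega^n_X)\to k$ be the trace map, \cite{RD}. If $\pi:C'\to C$ is a finite morphism of curves, then
\begin{equation}\label{deg}
\Tr_{C'}\circ\,\pi^*=\deg(\pi)\cdot\Tr_C.
\end{equation}
Both sides are zero when $\pi$ is inseparable. For $D\subset S$ as above, the residue sequence gives a connecting map $\delta_D:H^1(D,\Omega^1_D)\to H^2(S,\Omega^2_S)$. With a suitable sign convention for $\Tr_S$, which does not depend on $D$,
\begin{equation}\label{gysin}
\Tr_S\circ\,\delta_D=\Tr_D.
\end{equation}

\medskip

Let $C$ be a curve of genus $g$. The space $H^0(C,B_C)$ is the kernel of $\Car$ on $H^0(C,\Omega^1_C)$. The curve is superspecial if and only if $a(C)=g$, \cite{Oo1}, Theorem 2. For $\omega,\omega'\in H^0(C,B_C)$, write $\omega=df$ locally and put
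$$\langle\omega,\omega'\rangle=\Car(f\omega')\in H^0(C,\Omega^1_C).$$
Two choices of $f$ differ by a $p$-th power $h^p$, and $\Car(h^p\omega')=0$. So the local forms glue, and $\langle\omega,\omega'\rangle$ can be computed from any rational or formal primitive of $\omega$. The pairing commutes with pull-back. Hence a finite separable cover of a non-isotropic curve is non-isotropic.

A gap at a point $P\in C$ is an integer $\ord_P(\omega)+1$, where $\omega$ is a non-zero regular one-form. There are $g$ gaps, and the other positive integers are closed under addition. All but finitely many points $P$ have the following property, \cite{SV}, Theorem 1.5 and Corollary 1.9:
\begin{equation}\label{gap}
\text{if $n$ is a gap and $n\not\equiv 1 \pmod p$, then $n-1$ is a gap.}
\end{equation}

\medskip

The Abel--Jacobi map $\iota:C\to J$ induces isomorphisms
$$H^0(J,\Omega^1_J)\simeq H^0(C,\Omega^1_C),\qquad H^1(J,\OO_J)\simeq H^1(C,\OO_C),$$
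\cite{Mi2}. The inversion of $J$ acts by $-1$ on both spaces and by $+1$ on $H^0(J,\Omega^2_J)$. As $p$ is odd, it follows that all global one-forms on $J$ are closed. Since $\iota^*$ commutes with $\Car$, it also induces an isomorphism
\begin{equation}\label{BJ}
H^0(J,B_J)\simeq H^0(C,B_C).
\end{equation}

Finally, the algebraically trivial classes in $\CH_1(J)$ are generated by the images of the groups $\mathrm{Pic}^0(T)$, for curves $T$, under correspondences. These groups are divisible because $k$ is algebraically closed. So an algebraically trivial class is divisible by $p$. In particular the image of $\kappa(C)$ in $\CH_1(J)/p$ does not depend on the base point.

\section{One-cycles modulo $p$ and Raynaud's pairing}

For a smooth variety $X$ we put $Q_X=\Omega^1_X/B_X$. A morphism $\varphi:Y\to X$ of smooth varieties induces a map $\varphi^*:H^1(X,Q_X)\to H^1(Y,Q_Y)$, compatibly with composition. On a curve $C$ every one-form is closed, so $\Car$ defines a map of sheaves $Q_C\to\Omega^1_C$. For $\gamma\in H^1(C,Q_C)$ we put
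$$\int_C\gamma=\Tr_C(\Car\gamma)\in k.$$

Now let $X$ be smooth and projective and $\gamma\in H^1(X,Q_X)$. If $Z\subset X$ is an integral closed subscheme of dimension one with normalization $\nu:\widetilde Z\to X$, we put $\int_Z\gamma=\int_{\widetilde Z}\nu^*\gamma$. We extend this additively to all one-cycles. For a morphism $\varphi:Y\to X$ of smooth projective varieties and a one-cycle $Z$ on $Y$, we have
\begin{equation}\label{proj}
\int_{\varphi_*Z}\gamma=\int_Z\varphi^*\gamma.
\end{equation}
Indeed, we may take $Z$ integral. If $\varphi(Z)$ is a point, both sides vanish. Otherwise we apply \eqref{deg} to the induced map of normalizations, with which $\Car$ commutes.

\begin{prop}\label{rat}
For a smooth projective variety $X$ and $\gamma\in H^1(X,Q_X)$, the map $Z\mapsto\int_Z\gamma$ induces a homomorphism $\CH_1(X)/p\to k$.
\end{prop}

\begin{proof}
Since $p$ kills $k$, it is enough to prove that $\int_{\dv(u)}\gamma=0$ for an integral closed surface $V\subset X$ and $u\in k(V)^*$. By resolution of singularities of surfaces, there is a birational morphism $S\to V$ from a smooth projective surface such that the divisor $\sum n_iD_i$ of $u$ on $S$ has simple normal crossing support. The push-forward of this divisor is the divisor of $u$ on $V$, \cite{Fu}, Proposition 1.4. By \eqref{proj} we may assume $X=S$.

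Let $\mathcal W=\sum_i\Omega^2_S(D_i)$, the sum being taken in the sheaf of rational two-forms. Then $\mathcal W/\Omega^2_S$ is the direct sum of the sheaves $\Omega^2_S(D_i)/\Omega^2_S$, so the residues give an exact sequence
\begin{equation}\label{res}
0\to\Omega^2_S\to\mathcal W\to\bigoplus_i\Omega^1_{D_i}\to 0.
\end{equation}
For a local section $\eta$ of $\Omega^1_S$, put
$$\theta(\eta)=\Car\Big(\frac{du}{u}\wedge\eta\Big).$$
Locally $u=v\prod x_i^{n_i}$, where $v$ is a unit and $x_i$ is an equation of $D_i$. Therefore
$$\theta(\eta)=\Car\Big(\frac{dv}{v}\wedge\eta\Big)+\sum_i n_i\,\Car\Big(\frac{dx_i}{x_i}\wedge\eta\Big).$$
By \eqref{c2}, $\theta(\eta)$ is a section of $\mathcal W$ and its residue along $D_i$ is $n_i\,\Car(\eta|_{D_i})$. If $\eta=dh$, then $\frac{du}{u}\wedge\eta=-d\big(h\frac{du}{u}\big)$ is exact and $\theta(\eta)=0$. So $\theta$ induces a map of sheaves $Q_S\to\mathcal W$.

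The image of $\theta(\gamma)\in H^1(S,\mathcal W)$ in $\bigoplus_iH^1(D_i,\Omega^1_{D_i})$ is $\big(n_i\,\Car(\gamma|_{D_i})\big)_i$. This element is killed by the connecting map of \eqref{res}, which is the sum of the maps $\delta_{D_i}$. Applying $\Tr_S$ and using \eqref{gysin}, we get $\sum n_i\int_{D_i}\gamma=0$.
\end{proof}

\begin{rem}
This construction is modelled on the pairing of the logarithmic cycle class, \cite{Gro}, with dual classes, \cite{Mi1}. We do not use either theory.
\end{rem}

Next we construct classes in $H^1(X,Q_X)$. Let $\omega,\omega'\in H^0(X,B_X)$ and write $\omega=df$ locally. The rule
$$h\longmapsto h^pf\omega' \bmod B_X$$
is additive in $h$. It does not depend on $f$, because a $p$-th power times $\omega'$ is locally exact. So it defines a map of sheaves $\OO_X\to Q_X$. We denote the image of $\chi\in H^1(X,\OO_X)$ under this map by
$$\gamma(\omega,\omega',\chi)\in H^1(X,Q_X).$$
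This class is additive in each of its three arguments. A local primitive of $\omega$ pulls back to a local primitive of $\varphi^*\omega$, so
\begin{equation}\label{funct}
\varphi^*\gamma(\omega,\omega',\chi)=\gamma(\varphi^*\omega,\varphi^*\omega',\varphi^*\chi)
\end{equation}
for every morphism $\varphi$ of smooth varieties. On a curve $C$ we have $\Car(h^pf\omega')=h\,\langle\omega,\omega'\rangle$, and hence
\begin{equation}\label{serre}
\int_C\gamma(\omega,\omega',\chi)=\Tr_C\big(\chi\cup\langle\omega,\omega'\rangle\big).
\end{equation}

\begin{thm}\label{main}
If $C$ is not isotropic, then $\kappa(C)$ is not divisible by $p$ in $\CH_1(J)$. In particular $\kappa(C)$ is not algebraically trivial.
\end{thm}

\begin{proof}
By \eqref{BJ} there are $\omega,\omega'\in H^0(J,B_J)$ with $\langle\iota^*\omega,\iota^*\omega'\rangle\neq0$. By Serre duality on $C$ and the surjectivity of $\iota^*$ on $H^1(\OO)$, there is $\chi\in H^1(J,\OO_J)$ such that
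$$c=\Tr_C\big(\iota^*\chi\cup\langle\iota^*\omega,\iota^*\omega'\rangle\big)\neq0.$$
Let $\gamma=\gamma(\omega,\omega',\chi)$. By \eqref{funct} and \eqref{serre}, $\int_{[C]}\gamma=c$. On the other hand,
$$(-1)^*\gamma=\gamma(-\omega,-\omega',-\chi)=-\gamma.$$
So \eqref{proj} gives $\int_{\kappa(C)}\gamma=2c$, which is non-zero as $p$ is odd. By Proposition \ref{rat}, $\kappa(C)$ is not divisible by $p$. The last assertion follows because algebraically trivial classes are divisible by $p$.
\end{proof}

\section{Supersingular curves with non-trivial Ceresa cycles}

We begin with fiber products of two elliptic curves over the line. Such curves are a known source of superspecial curves and of curves with many points, \cite{Oo2}, \cite{Ho}.

\begin{thm}\label{genus3}
For every odd prime $p$ there is a superspecial curve of genus $3$ over $\Fbar$ which is not isotropic. Its Ceresa cycle is not algebraically trivial.
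\end{thm}

\begin{proof}
Choose a supersingular elliptic curve over $\Fbar$ and write it as $y^2=x\,q(x)$, where $q(x)=x^2+bx+1$ has distinct roots. Put
$$q(x)^m=\sum_{j=0}^{p-1}A_jx^j.$$
Then $A_0=1$ and $A_{p-1-j}=A_j$. Since $dx/y=y^{-p}x^mq(x)^m\,dx$ is killed by $\Car$, we have $A_m=0$. Consider the polynomials
$$H(T)=\sum_{j}A_j^2\,T^j,\qquad R(T)=\sum_{j\neq m}\frac{A_j^2}{m-j}\,T^j.$$
Both have degree $p-1$. Also $H(0)=1$ and $H=mR-TR'$.

We claim that some root of $H$ is not a root of $R$. Suppose not, and let $t_1,\dots,t_r$ be the distinct roots of $H$. They are non-zero. If $e_i$ is the multiplicity of $t_i$ in $R$, then $1\leq e_i\leq p-1$, so its multiplicity in $H=mR-TR'$ is exactly $e_i-1$. This gives
$$p-1=\sum(e_i-1)<\sum e_i\leq p-1,$$
which is absurd. We fix $t$ with $H(t)=0$ and $R(t)\neq0$.

Let $P(x)=q(x)q(tx)$. The polynomial $P^m$ has degree $2p-2$, and its coefficient of $x^{p-1}$ is $\sum A_{p-1-j}A_jt^j=H(t)$. So $\Car(P^mdx)=0$. This implies that $q(x)$ and $q(tx)$ are coprime. Indeed, if $\alpha$ were a common root, then $P$ would vanish to order exactly $2$ at $\alpha$. Then $P^mdx$ would vanish to order exactly $p-1$ there, and $\Car(P^mdx)\neq0$ by \eqref{c1}.

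Let $C$ be the curve with function field $\Fbar(x,y,z)$, where
$$y^2=x\,q(x),\qquad z^2=x\,q(tx).$$
It is a $(\mathbb Z/2)^2$-cover of the line, branched at $0$, $\infty$ and the four roots of $P$. By the Hurwitz formula its genus is $3$. The function $w=yz/x$ satisfies $w^2=P(x)$. The forms $dx/y$, $dx/z$ and $dx/w$ are pulled back from regular forms on the three quotients of genus one. They belong to distinct characters, so they are a basis of $H^0(C,\Omega^1_C)$. We have
$$\frac{dx}{z}=z^{-p}\sum_jA_jt^jx^{m+j}\,dx,\qquad \frac{dx}{w}=w^{-p}P^m\,dx.$$
Thus $\Car$ kills all three forms, and $C$ is superspecial.

A primitive of $dx/y$ is $y^{-p}G(x)$, where
$$G(x)=\sum_{i\neq m}\frac{A_i}{m+i+1}\,x^{m+i+1}.$$
Therefore
$$\Big\langle\frac{dx}{y},\frac{dx}{z}\Big\rangle
=\frac{1}{yz}\,\Car\Big(\sum_{i\neq m}\sum_j\frac{A_iA_jt^j}{m+i+1}\,x^{p+i+j}\,dx\Big).$$
Since $0\leq i+j\leq 2p-2$, only the terms with $i+j=p-1$ contribute. For these, $A_i=A_j$ and $m+i+1\equiv m-j$ modulo $p$. So the coefficient of $x^{2p-1}$ in the double sum is $R(t)$, and
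$$\Big\langle\frac{dx}{y},\frac{dx}{z}\Big\rangle=R(t)^{1/p}\,\frac{dx}{w}\neq0.$$
We conclude by Theorem \ref{main}.
\end{proof}

\begin{rem}\label{greg}
In genus $3$ the Ceresa cycle has codimension two. So Theorem \ref{genus3} contradicts the statement in \cite{Gre} that homological and algebraic equivalence agree for codimension two cycles on supersingular abelian varieties over $\Fbar$. We do not examine the argument of that paper here. The simplest counterexample is the superspecial quartic $y^3-y=x^4$ in characteristic $3$. The forms $dx$ and $x\,dx$ are regular and exact on it, and $\langle dx,x\,dx\rangle=\Car(x^2dx)=dx$.
\end{rem}

Bounds for $a(C)$ derived from linear systems on $C$ go back to \cite{Re}. The next proof combines such an argument with isotropy.

\begin{thm}\label{anum}
If $C$ has genus $g$ and $\kappa(C)$ is divisible by $p$ in $\CH_1(J)$, then
$$5a(C)\leq 4g+\frac{p-1}{2}.$$
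\end{thm}

\begin{proof}
The inequality is clear if $g\leq1$, so let $g\geq2$. By Theorem \ref{main}, $C$ is isotropic. Fix a point $P$ satisfying \eqref{gap}. For each $j\geq0$, the gaps in the block $\{jp+1,\dots,jp+p\}$ form an initial segment of that block. Let $l_j$ be its length, and put
$$L=\sum_j\min(l_j,m),\qquad h_j=\max(l_j-m,0).$$
Then $\sum h_j=g-L$.

We first show that $a(C)\leq L$. The non-zero forms in $H^0(C,B_C)$ give $a(C)$ distinct gaps at $P$. Let $x$ be a local parameter at $P$ and let
$$\omega=(cx^n+\cdots)\frac{dx}{x},\qquad\omega'=(c'x^{n'}+\cdots)\frac{dx}{x}\qquad(cc'\neq0)$$
be two such forms. By \eqref{c1}, $p$ divides neither $n$ nor $n'$, and $\omega$ has a formal primitive $f=cx^n/n+\cdots$. The leading term of $f\omega'$ is $(cc'/n)\,x^{n+n'}dx/x$. As $\Car(f\omega')=0$, $p$ does not divide $n+n'$. So these $a(C)$ gaps lie in at most $m$ residue classes modulo $p$. For $1\leq i\leq p$, the number of gaps congruent to $i$ is $\#\{j: l_j\geq i\}$, which is a non-increasing function of $i$. Hence any $m$ residue classes contain at most as many gaps as the classes of $1,\dots,m$. These contain exactly $L$ gaps.

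Next we show that for all $i,j\geq0$,
\begin{equation}\label{semi}
\min(l_{i+j+1},m)\leq h_i+h_j.
\end{equation}
We may assume $h_i+h_j<m$. Then $l_i<m+h_i+1\leq p$, so $ip+m+h_i+1$ is not a gap. Likewise $jp+m+h_j+1$ is not a gap. Their sum
$$(i+j+1)p+h_i+h_j+1$$
is therefore not a gap, which gives $l_{i+j+1}\leq h_i+h_j$.

We sum \eqref{semi} over all pairs $(i,j)$ with $j=i$ or $j=i+1$. Each positive integer occurs once as $i+j+1$, and each $h_i$ occurs at most four times on the right. Adding $\min(l_0,m)\leq m$, we obtain $L\leq m+4(g-L)$. Thus $5a(C)\leq5L\leq4g+m$.
\end{proof}

\begin{cor}\label{ssp}
The Ceresa cycle of a superspecial curve of genus $g>(p-1)/2$ is not algebraically trivial. This bound is sharp for every odd $p$.
\end{cor}

\begin{proof}
The first statement is the case $a(C)=g$ of Theorem \ref{anum}. For the second, take the curve $y^2=x^p-x$ of genus $m$. The forms
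$$x^i\,\frac{dx}{y}=-2\,(x^p-y^2)^i\,dy,\qquad 0\leq i<m,$$
are a basis of its regular one-forms. Each is $dy$ times a polynomial in $y$ of degree at most $p-3$ whose coefficients are $p$-th powers. So each is exact, and the curve is superspecial. If the base point is a ramification point of $x$, the image of the curve in $J$ is stable under $-1$ and the Ceresa cycle is zero.
\end{proof}

\begin{thm}\label{AS}
Let $C$ be the curve $y^p-y=f(x)$, where $f$ is a polynomial of degree $d$ prime to $p$. If $d\geq 3$, then $C$ is not isotropic. Hence $\kappa(C)$ is algebraically trivial if and only if $d\leq 2$.
\end{thm}

\begin{proof}
If $d\leq2$, the function $y$ has degree at most $2$ and $\kappa(C)$ is algebraically trivial. Suppose $d\geq3$. The curve is \'etale over the affine $x$-line, has genus $(p-1)(d-1)/2$, and has one point $\infty$ at infinity. There $x$ and $y$ have poles of orders $p$ and $d$, and the divisor of $dx$ is $(pd-p-d-1)\infty$. So for $i,j\geq0$ the form $x^iy^jdx$ is regular if and only if
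\begin{equation}\label{reg}
d(j+1)<p(d-1-i).
\end{equation}
Write $p-2=ds+r$ with $0\leq r<d$, and put $i=\lceil r/2\rceil$, $i'=\lfloor r/2\rfloor$. We claim that
$$\omega=x^i\,dx,\qquad\omega'=x^{i'}y^s\,dx$$
are regular.

\smallskip\noindent
{\bf First case: $d>p$.} Here $s=0$ and $i'\leq i=m$. Since $d-1-m\geq d/2$, \eqref{reg} holds for both forms.

\smallskip\noindent
{\bf Second case: $3\leq d<p$.} We have $i'\leq i\leq\lfloor d/2\rfloor\leq d-2$, so the right side of \eqref{reg} is at least $p$ for both forms. Thus $\omega$ is regular. For $\omega'$ the left side is $p-2-r+d$. If $r=d-1$, this is $p-1$. If $r\leq d-2$, then $i'\leq\lfloor d/2\rfloor-1\leq d-3$, and the right side is at least $2p>p-2-r+d$. So $\omega'$ is regular too.

\smallskip
Now $\omega'=x^{i'}(y^p-f(x))^s\,dx$. Regard the coefficient of $dx$ as a polynomial in $x$ over $k[y^p]$. It has degree $i'+ds=p-2-i$, and its leading coefficient is a constant $c\in k^*$. So $\omega$ and $\omega'$ are exact, and
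$$\langle\omega,\omega'\rangle=\Car\Big(\frac{x^{i+1}}{i+1}\,\omega'\Big)=\Big(\frac{c}{i+1}\Big)^{1/p}dx\neq0.$$
Theorem \ref{main} finishes the proof.
\end{proof}

\begin{prop}\label{fermat}
Let $N>p$ be prime to $p$ and let $f$ be a separable polynomial of degree $N$. Then the plane curve $y^N=f(x)$ is not isotropic.
\end{prop}

\begin{proof}
The curve is smooth, so $x^iy^j\,dx/y^{N-1}$ is regular for $i,j\geq0$ and $i+j\leq N-3$. Taking $j=N-1-p$, we see that $x^i\,dx/y^p$ is regular for $0\leq i\leq p-2$. These forms are exact, and
\[
\Big\langle\frac{dx}{y^p},\frac{x^{p-2}dx}{y^p}\Big\rangle=\Car\Big(\frac{x^{p-1}dx}{y^{2p}}\Big)=\frac{dx}{y^2}\neq0.\qedhere
\]
\end{proof}

\begin{rem}
If $F$ is an additive polynomial of degree $p^h$ with $h\geq1$, the curve $y^p-y=xF(x)$ is supersingular of genus $p^h(p-1)/2$, \cite{GV}, section 13. The Fermat curve of degree $N$ is supersingular if some power $p^n$ is congruent to $-1$ modulo $N$, because it is then a quotient of the Hermitian curve of degree $p^n+1$. By Theorem \ref{AS} and Proposition \ref{fermat}, the Ceresa cycle is algebraically non-trivial for all curves of the first kind and for those of the second kind with $N>p$. This includes all Hermitian curves in odd characteristic.
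\end{rem}

If supersingularity is not required, every genus $g\geq3$ occurs.

\begin{prop}\label{allg}
For every $g\geq3$ there is a curve $C$ of genus $g$ over $\Fbar$ such that $\kappa(C)$ is not divisible by $p$ in $\CH_1(J)$.
\end{prop}

\begin{proof}
It is enough to find a non-isotropic curve. For $g=3$ this is Theorem \ref{genus3}. For $g\geq5$ we take a connected double cover of that curve with $2g-10$ branch points.

For $g=4$ we keep the notation of the proof of Theorem \ref{genus3} and put $P_s(x)=(x-s)\,q(t(x-s))$. The coefficient of $x^{2p-1}$ in $G(x)P_s(x)^m$ is a polynomial in $s$ whose value at $0$ is $R(t)\neq0$. Choose $s$ such that this coefficient is non-zero and $P_s(x)$ is prime to $x\,q(x)$. The equations $y^2=x\,q(x)$ and $z^2=P_s(x)$ define a $(\mathbb Z/2)^2$-cover of the line with seven branch points, which has genus $4$. The second elliptic curve has only been translated, so $dx/y$ and $dx/z$ are still regular and exact. Their pairing is $(yz)^{-1}\Car(GP_s^m\,dx)$, and it is non-zero by the choice of $s$.
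\end{proof}

We end with curves in characteristic zero.

\begin{cor}\label{char0}
Let $C$ be a curve over $\Qbar\subset\CC$ with good reduction at a place $v$ of odd residue characteristic $p$. If the reduction is not isotropic, then $\kappa(C)$ is not divisible by $p$ in $\CH_1(J_\CC)$, and it is not algebraically trivial.
\end{cor}

\begin{proof}
Take the base point in $C(\Qbar)$. A relation $\kappa(C)=pz$ over $\CC$ spreads out over a smooth variety over $\Qbar$. Restricting it to a closed point gives such a relation over $\Qbar$, hence over a number field. After enlarging this field, $C$ has a smooth projective model at $v$ and $J$ extends to an abelian scheme. The specialization homomorphism, \cite{Fu}, 20.3, sends $\kappa(C)$ to the Ceresa cycle of the reduction. This contradicts Theorem \ref{main}. Algebraically trivial classes are divisible over $\CC$ as well.
\end{proof}

For instance, by Proposition \ref{fermat}, the Ceresa cycle of the complex Fermat curve of degree $N$ is not divisible by any odd prime $p<N$ which does not divide $N$.

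\begin{ex}\label{picard}
Let $C$ be the plane quartic $y^3=x^4+1$ over $\Qbar$, with the point at infinity as base point. Its Ceresa cycle has finite order $n$ in $\CH_1(J)$, \cite{LS}, section 1.2.

Choose $\lambda$ and $\mu$ with $\lambda^2=-3$ and $\mu^4=\lambda^3$. The substitution $x=\mu X$, $y=1+\lambda Y$ gives
$$X^4=Y^3-\lambda Y^2-Y.$$
So $C$ has good reduction above $3$, and the reduction is $Y^3-Y=X^4$. By Theorem \ref{AS} and Corollary \ref{char0}, $\kappa(C)$ is not divisible by $3$ over $\CC$. Hence its class in $\Griff_1(J_\CC)$ has finite order divisible by $3$.

Now let $p\equiv-1$ modulo $12$, and let $i$ and $\zeta$ be primitive fourth and third roots of unity in $\Fbar$. The automorphism $(x,y)\mapsto(ix,\zeta y)$ acts on the basis $dx/y^2$, $x\,dx/y^2$, $dx/y$ with eigenvalues $i\zeta$, $-\zeta$, $i\zeta^2$. The Cartier operator sends the eigenspace of $\xi$ to the eigenspace of $\xi^{1/p}=\xi^{-1}$, which is zero in all three cases. So the reduction is superspecial. The order of its Ceresa class divides $n$, and it is a power of $p$ by \cite{GJ}, Theorem 5.1. If $p\nmid n$, the class is zero.

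\begin{center}
\begin{tabular}{|c|c|}
\hline
base field & Ceresa class in $\Griff_1(J)$\\
\hline
$\CC$ & non-zero, of finite order\\
\hline
$\overline{\mathbb F}_3$ (the good reduction above) & non-zero\\
\hline
$\Fbar$, $p\equiv-1$ modulo $12$, $p\nmid n$ & zero\\
\hline
\end{tabular}
\end{center}

In particular, the condition on the genus in Corollary \ref{ssp} cannot be replaced by the condition that the curve is not hyperelliptic.
\end{ex}

\end{document}
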